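\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers \theoremstyle{definition}
\newtheorem{s}{}[subsection]
\theoremstyle{plain}
\newtheorem{thm}[s]{Theorem}
\newtheorem{prop}[s]{Proposition}
\newtheorem{lem}[s]{Lemma}
\newtheorem{cor}[s]{Corollary}

\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Ad}{{\mathrm{Ad}}}
\newcommand{\Gr}{{\mathrm{Gr}}}
\newcommand{\pr}{{\mathrm{pr}}}
\DeclareMathOperator{\Hom}{Hom}
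\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spec}{Spec}

\title[A Borel-Weil theorem for affine Springer fibers]
{\bf A Borel-Weil theorem for affine Springer fibers at every level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a simple, simply-connected group over $\C$, and let
$\Gr_{G,u}\subset\Gr_G$ be the affine Springer fiber of a regular semisimple
element, with its non-reduced structure. We prove that every ample line bundle
$\calL^k$ on $\Gr_G$ has no higher cohomology on $\Gr_{G,u}$, and that its
sections on $\Gr_{G,u}$ extend to $\Gr_G$. The dual of the space of sections is
therefore a submodule of $L(k\Lambda)$ under the Heisenberg group attached to
$u$. Its rank is exactly $k^{\dim\Gr_{G,u}}$ times the volume of the fiber modulo
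translations. These submodules exhaust $L(k\Lambda)$. They are cut out by the
fields of one vertex algebra, which gives the commutant of every Heisenberg
subgroup. This extends the geometric form of the Frenkel-Kac-Segal construction
to all levels and all types. We also obtain a character formula that
interpolates between a lattice theta function and the Weyl-Kac formula.
\end{abstract}
\maketitle

\section*{Introduction}
\subsection{Heisenberg subgroups and affine Springer fibers}

\begin{s}
Let $G$ be a simple, simply-connected algebraic group over $\C$, with Lie algebra
$\fg$. Put $\K=\C((t))$ and $\calO=\C[[t]]$. Let $\calL$ be the ample generator
of the Picard group of the affine Grassmannian $\Gr_G=G_\K/G_\calO$. By
\cite{Ku} and \cite{Ma}, the dual of $\Gamma(\Gr_G,\calL^k)$ is the integrable
vacuum module $L(k\Lambda)$ of level $k\geq1$.

A maximal torus $J$ of $G$ over $\K$ has a preimage $\hat J$ in the central
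extension of $G_\K$, called a Heisenberg subgroup. If $G$ is simply-laced, then
$L(\Lambda)$ is an irreducible $\hat J$-module. For split $J$ this is the theorem
of Frenkel-Kac and Segal \cite{FK}, \cite{Se}, and for the other tori it is
proved in \cite{KKLW} and \cite{KP}. At higher level, or for other $G$, the
multiplicity spaces are infinite dimensional. They are subtle already for $SL_2$,
where those of level three carry the Rogers-Ramanujan identities \cite{LW}.
\end{s}

\begin{s}
Zhu \cite{Zh} proved the Frenkel-Kac-Segal theorem by restricting sections of
$\calL$ to the non-reduced ind-scheme $\Gr_T$, where $T\subset G$ is a maximal
torus. He observed that $\Gr_T$ is one of the affine Springer fibers
\[\Gr_{G,u}=\{gG_\calO\mid \Ad_g^{-1}u\in\fg_\calO\},\qquad
u\in\fg(\K)\mbox{ regular semisimple},\]
of Kazhdan and Lusztig \cite{KL}. He proposed that, for simply-laced $G$, the
other affine Springer fibers should account for the other realizations of
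$L(\Lambda)$ (\cite{Zh}, \S0.3).

At higher level or in other types, restriction to $\Gr_T$ is no longer an
isomorphism. The purpose of this paper is to find the general theorem behind this
picture. We determine the cohomology of all positive powers of $\calL$ on all
affine Springer fibers, for all $G$.
\end{s}

\subsection{Main results}

\begin{s}
Fix $k\geq1$, and write $V=L(k\Lambda)$, with highest weight vector $v_0$. Let
$u\in\fg(\K)$ be regular semisimple with $\Gr_{G,u}\neq\emptyset$, and let $J$ be
its centralizer. We always give $\Gr_{G,u}$ the ind-scheme structure defined by
the condition above. Then
\[V_u=\Gamma(\Gr_{G,u},\calL^k)^*\]
is a $\hat J$-module with a natural map to $V$. The main theorem is the
following.
\end{s}

\begin{thm}\label{BW}
For all $G$, $u$ and $k\geq1$:

(1) $H^i(\Gr_{G,u},\calL^k)=0$ for $i>0$.

(2) The restriction $\Gamma(\Gr_G,\calL^k)\to\Gamma(\Gr_{G,u},\calL^k)$ is
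surjective. Thus $V_u\subset V$, and $V$ is the increasing union of the
$\hat J$-submodules $V_{t^nu}$.

(3) If $\Ad_g^{-1}u$ lies in $\fg(\calO)$ and is regular modulo $t$, then the
line $g\cdot\C v_0$ generates the $\hat J$-module $V_u$.
\end{thm}

\begin{s}
So the modules $V_u$ are to affine Springer fibers what Demazure modules are to
Schubert varieties. We next compute their size. For a $\hat J$-module $M$, let
$\Omega(M)$ be its vacuum space, that is, the invariants of the pro-unipotent
part of $\hat J$. The lattice $\Pi$ of translations in $J(\K)$ permutes the
weight spaces of $\Omega(M)$ freely. The \emph{rank} $\rk M$ is the sum of the
dimensions of these weight spaces, one from each orbit. If $u$ is elliptic, then
$\rk M=\dim\Omega(M)$.

Let $\delta=\dim\Gr_{G,u}$; an explicit formula for it is proved in \cite{Be}.
Put
\[\vol(u)=\frac{1}{\delta!}\sum_{Y}\int_Yc_1(\calL)^\delta,\]
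where $Y$ runs over the $\delta$-dimensional irreducible components of
$(\Gr_{G,u})_{red}$ modulo $\Pi$.
\end{s}

\begin{thm}\label{rank}
The $\hat J$-module $V_u$ has finite length, and
$\rk V_u=k^\delta\vol(u)$.
\end{thm}

This is an exact formula, with no terms of lower order in $k$, just as for theta
functions on an abelian variety.

\begin{s}\label{def W}
There is also an algebraic description of $V_u$. Consider the vertex algebra
\[\W=(V\otimes\C[\fg_\calO])^{G_\calO}\]
of equivariant polynomial maps $\phi:\fg_\calO\to V$. It does not depend on $u$
or $J$. For $x\in\fg(\K)$, let $x_z=x(z+t)\in\fg(\C((z))[[t]])$ be its Taylor
expansion at $z$. Then $\phi(x_z)\in V\otimes\C((z))$. Using the vertex operators
$\Y$ of $V$, we obtain a field on $V$,
\[\phi(x;z)=\Y(\phi(x_z),z)=\sum_{m\in\Z}\phi_m(x)z^m.\]
\end{s}

\begin{thm}\label{commutant}
(1) The operators $\phi_m(u)$, for $\phi\in\W$ and $m\in\Z$, commute with
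$\hat J$. Every $\hat J$-endomorphism of $V$ agrees on any given $V_{t^nu}$ with
a finite linear combination of them.

(2) $V_u=\{v\in V\mid \phi(u;z)v\in V[[z]]\mbox{ for all }\phi\in\W\}$.
\end{thm}

Part (1) is the form that the Frenkel-Kac-Segal theorem takes at every level.
When $G$ is simply-laced and $k=1$, the fields $\phi(u;z)$ are scalars. One then
recovers the irreducibility theorem of \cite{KP}, and $V_u=V$, as expected in
\cite{Zh}. This determines the constant in Theorem \ref{rank}.

\begin{cor}\label{ADE}
Let $G$ be simply-laced, and let $d_J$ be the rank of the irreducible
$\hat J$-module $L(\Lambda)$. Then $\vol(u)=d_J$, and $\rk V_u=d_Jk^\delta$ for
all $k\geq1$.
\end{cor}

For example, let $G=SL_n$, and let $u$ have characteristic polynomial $y^n-t^m$
with $m$ prime to $n$. Then $d_J=1$ and $\dim\Omega(V_u)=k^{(m-1)(n-1)/2}$. As
$m$ grows, these finite dimensional spaces exhaust the principal vacuum space of
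\cite{LW}.

For the split torus we compute the character. Let $r$ be the rank of $G$, $\Phi$
its root system and $R_G$ its coroot lattice. Let $d_1,\ldots,d_r$ be the degrees
of the basic invariants, and put $(q)_n=(1-q)\cdots(1-q^n)$.

\begin{thm}\label{character}
Let $\rho\in\ft$ be regular, and let $u=t^n\rho$ with $n\geq0$. Then, as
meromorphic functions for $0<|q|<1$,
\[\ch V_u=\frac{\prod_{i=1}^r(q)_{nd_i}}{(q)_n^r\,(q)_\infty^r}
\sum_{\lambda\in R_G}
\frac{q^{k(\lambda,\lambda)/2}e^{k\iota\lambda}}
{\prod_{\alpha\in\Phi}\prod_{j=1}^n(1-q^{j+\langle\alpha,\lambda\rangle}e^\alpha)}.\]
\end{thm}

For $n=0$ this is the character of a lattice vertex algebra, and for
$n\to\infty$ it becomes the Weyl-Kac formula. By Theorem \ref{BW}, the right hand
side times $(q)_\infty^r$ has nonnegative coefficients, which weakly increase
with $n$.

\subsection{Earlier work and the method}

\begin{s}
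The results of \cite{Zh} on fixed point subschemes of Schubert varieties were
extended to type $E_6$ and to twisted groups by Besson and Hong \cite{BH}; see
also \cite{BL}. In finite dimensions, the counterpart of Theorem \ref{BW} is
Broer's work on line bundles on the Springer resolution \cite{Br}. The global
counterparts of our sections are theta functions on Hitchin fibers. They are
studied at level one in \cite{BNR} and \cite{Fa}, and on the whole moduli space
of Higgs bundles in \cite{AGP} and \cite{HL}. Our arguments are local and do not
use these papers. The sum in Theorem \ref{character} is a specialized affine
Hall-Littlewood function in the sense of \cite{Vi}.

The space $\W$ was studied by Fishel, Grojnowski and Teleman \cite{FGT} in
connection with the Brylinski filtration, and their vanishing theorem is our main
outside input. The passage from $G_\calO$-invariant states to $G_\K$-invariant
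operators is modelled on the construction of the center at the critical level
\cite{FF}.
\end{s}

\begin{s}
The proof compares $\Gr_{G,u}$ with the affine scheme $Z$ of arcs in $\fg$ that
have the same invariants as $u$. We show that
\[\Hom_{\hat J}(H^i(\Gr_{G,u},\calL^k)^*,V)\cong H^i(G_\calO,V\otimes\C[Z]).\]
This is a descent statement along a map that need not have local sections. It is
in the spirit of proper descent \cite{GR}, and we prove it directly. For $i>0$ it
gives the vanishing. For $i=0$ it shows that every homomorphism $V_u\to V$ comes
from some $\phi\in\W$. The operator $\phi_0(u)$ then extends this homomorphism to
$V$, which forces $V_u\to V$ to be injective.

We do not treat other parahoric subgroups, or intersections with Schubert
varieties. For non-simply-laced $G$ we do not evaluate $\vol(u)$ in closed form.
\end{s}

\subsection{Contents}
In \S\ref{prelim} we describe modules over $\hat J$ and the scheme $Z$, and
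construct finite covers of $Z$. In \S\ref{main proof} we prove the descent
statement, Theorems \ref{BW} and \ref{commutant}, and deduce Corollary \ref{ADE}
from Theorem \ref{rank}. In \S\ref{size} we prove Theorems \ref{rank} and
\ref{character}.

\subsection{Notation and conventions}
Subscripts $\calO$ and $\K$ denote arc schemes and loop ind-schemes. We write
$G_n$ and $\fg_n$ for the jets modulo $t^n$. The normalized invariant form
$(\,,\,)$ induces $\iota:\ft\to\ft^*$, and $K$ is the central element of the
affine algebra $\hat\fg$. A hat on a subgroup of $G_\K$ denotes its preimage in
the central extension, which is split over $G_\calO$. The center of $G$ is $C_G$.

For an ind-projective $X$, we put $H^i(X,-)=\varprojlim H^i(Y,-)$ and
$H^i(X,-)^*=\varinjlim H^i(Y,-)^*$, where $Y$ runs over the projective closed
subschemes. Representations and group cohomology are algebraic. Quasi-coherent
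sheaves on an affine scheme are identified with modules. Our coordinate rings
have countable dimension over $\C$, so every nonempty locally closed subset of
their spectra contains a $\C$-point.

\section{Heisenberg groups and arcs}\label{prelim}

\subsection{Modules over the Heisenberg group}

\begin{s}
The torus $J$ is conjugate to $T$ over a finite extension $\C((s))$ of $\K$. This
identifies $J_\K$ with the loops in $T$, in the variable $s$, that are fixed by
an element $w$ of the Weyl group combined with a rotation of $s$. Hence
\[J_\K=J^-\times\Pi\times D\times J^+.\]
Here $D=T^w$, and $\Pi$ is a lattice of monomial loops of rank $\dim D$. The Lie
algebra $\fj$ of $J_\K$ is graded by the degree in $s$. The formal group $J^-$
has Lie algebra $\fj_{<0}$, and the pro-unipotent group $J^+$ has Lie algebra
$\fj_{>0}$. We put $Q=D\times J^+$.

In the central extension, the bracket of $\xi,\eta\in\fj$ is
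$\res(d\xi,\eta)K$. Conjugation by $j\in J_\K$ changes a lift of $\xi$ by
$\pm\res(j^{-1}dj,\xi)K$. Both differential forms are unchanged when $J$ is
conjugated into $T$. So $\fj_{<0}\oplus\fj_{>0}$ lifts to a nondegenerate
Heisenberg algebra commuting with $\hat\Pi$ and $\hat D$. Moreover $J^+$ lifts
uniquely to $\hat J$, and the neutral component $\hat D^0$ is central in $\hat D$.
The lattice $\Pi$ permutes the level $k$ characters of $\hat D^0$ freely.

All $\hat J$-modules below have level $k$, and $\Omega(M)=M^{J^+}$. Restriction
to $\hat Q$ has the exact left adjoint
\[\ind E=\C[\Pi]\otimes\mathrm{Sym}(\fj_{<0})\otimes E.\]
\end{s}

\begin{lem}\label{Heis}
(1) The category of $\hat J$-modules is semisimple. The rank is additive, and
modules of finite rank have finite length.

(2) If $E$ is a finite dimensional $\hat Q$-module of level $k$, then
$\rk\ind E=\dim E$, and $H^i(Q,V\otimes E^*)=0$ for $i>0$.

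(3) If $M\neq0$ and $C_G$ acts trivially on $M$, then
$\Hom_{\hat J}(M,V)\neq0$.
\end{lem}

\begin{proof}
By \cite{Kac} Lemma 9.13, $M=F\otimes\Omega(M)$, where
$F=\mathrm{Sym}(\fj_{<0})$ is the Fock module. As $\Pi$ permutes the weights
freely, $\Omega(M)$ is induced from the reductive group $\hat D$. For the same
reason, a simple $\hat D$-module induces a simple module. This gives (1). The
formula for $\rk\ind E$ is clear if $J^+$ acts trivially on $E$, and it follows
in general by additivity. Since $F\cong\C[J^+]$ as a $J^+$-module, $V\otimes E^*$
is injective over $J^+$. This gives (2).

For (3), let $\hat C$ be the center of $\hat D/\mu_k$, and let $C\supset C_G$ be
its image in $D$. A simple $\hat D$-module of level $k$ is determined by the
character through which $\hat C$ acts. So it is enough to show that every level
$k$ character of $\hat C$ that is trivial on $C_G$ occurs in $V$. The
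restrictions of the roots generate the character group of $C/C_G$ as a monoid. It
therefore suffices to show that the set of $\hat C$-weights of $V$ is stable
under adding such a restriction $\alpha\neq0$.

Let $v\neq0$ be a weight vector. Choose $\xi,\eta\in\fg(\K)$ of weights
$\alpha,-\alpha$ with $(\xi,\eta)=1$, and lift each $t^{-n}\xi$ to a vector of
weight $\alpha$ in $\hat\fg$. We have
$[t^n\eta,t^{-n}\xi]=[\eta,\xi]+(n+c)K$, with $c$ independent of $n$. Also
$t^n\eta$ kills $v$ for large $n$. If $t^{-n}\xi$ killed $v$ for two large values
of $n$, then so would $K$, which is absurd.
\end{proof}

\subsection{Arcs with given invariants}

\begin{s}
Let $\chi=(p_1,\ldots,p_r):\fg\to\fc=\A^r$ be given by the basic invariants. Put
$a=\chi(u)\in\fc(\calO)$, and let $\fm_a\subset\C[\fc_\calO]$ be its maximal
ideal. Let
\[Z=\chi^{-1}(a)\subset\fg_\calO\]
be the scheme-theoretic fiber. An arc or a jet is called regular if it is regular
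modulo $t$. By Kostant's section \cite{Ko}, the regular points of $Z(\C)$ form
one $G(\calO)$-orbit. We use the following two known results.
\end{s}

\begin{thm}\label{known}
(1) {\rm(\cite{Mu}, Appendix by Eisenbud and Frenkel)} The morphism
$\fg_n\to\fc_n$ is flat, and its fiber over $0$ is irreducible.

(2) {\rm(\cite{FGT}, Theorem E)} For $k\geq1$ and $i>0$, one has
$H^i(G_\calO,V\otimes\C[\fg_\calO])=0$.
\end{thm}

In \cite{FGT}, (2) is stated for the restricted relative Lie algebra cohomology
of $(\fg[t],\fg)$, which computes the cohomology of $G_\calO$.

\begin{cor}\label{Koszul}
$H^i(G_\calO,V\otimes\C[Z])$ vanishes for $i>0$, and equals $\W/\fm_a\W$ for
$i=0$.
\end{cor}

\begin{proof}
By (1), the coordinates of $\chi-a$ modulo $t^n$ form a regular sequence of
invariants. By (2), their Koszul complex, tensored with $V$, is a finite
resolution by acyclic modules. Take invariants, and then the direct limit over
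$n$.
\end{proof}

\begin{lem}\label{Newton}
For $e$ large let $\A=t^{e+1}\calO^r$, regarded as an infinite dimensional affine
space with trivial $G_\calO$-action. For $n>2e$ there is a closed subscheme
$Z_n\subset\fg_n$, with preimage $Z^+\subset\fg_\calO$, such that
\[Z\times\A\to Z^+,\qquad(x,b)\mapsto\theta_b(x)=x+\sum_ib_i\nabla p_i(x),\]
is a $G_\calO$-equivariant isomorphism. The scheme $Z_n$ is integral and is cut
out by a regular sequence of invariant functions. In particular, $Z$ is integral.
\end{lem}

\begin{proof}
By invariance, $\chi(\theta_b(x))=P(\chi(x),b)$ for a polynomial map
\[P(c,b)=c+S(c)b+O(b^2),\qquad S_{ij}=(\nabla p_i,\nabla p_j).\]
The matrix $S(a)$ is invertible over $\K$. Choose $e$ with $t^eS(a)^{-1}$
integral. Put $U=a+S(a)\A$ and $Z^+=\chi^{-1}(U)$. Since $U$ is the preimage of
an affine subspace of $\fc_n$, this defines $Z_n$.

Let $R$ be a $\C$-algebra and $c\in U(R)$. Then $c\equiv a$ modulo $t^{e+1}$, so
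$S(c)\in S(a)GL_r(R[[t]])$. By successive approximation,
$P(c,-):\A(R)\to U(R)$ is bijective. Thus for $x\in Z^+(R)$ and $c'\in U(R)$
there is a unique $b\in\A(R)$ with $\chi(\theta_b(x))=c'$.

The $\nabla p_i$ form a basis of the covariants $\fg\to\fg$ over the invariants
\cite{Ko}. So for $b,b'\in\A(R)$ we have
$\theta_{b'}\theta_b(x)=\theta_{b''}(x)$ with $b''\in\A(R)$. If this element has
the same invariants as $x$, then $b''=0$ by uniqueness. Hence moving from the
fiber over $a$ to the fiber over $c'$, and moving back, are inverse operations.
This gives the isomorphism.

By Theorem \ref{known}(1), $Z_n$ is cut out by a regular sequence. The irregular
jets form a closed cone, which meets the irreducible fiber over $0$ in a subset
of smaller dimension. So the regular jets are dense in every fiber of
$\fg_n\to\fc_n$. On the regular jets this map is smooth with irreducible fibers.
Hence $Z_n$ is irreducible and generically reduced. Being Cohen-Macaulay, it is
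integral.
\end{proof}

\subsection{Finite covers of $Z$}

\begin{s}
Write $X=\Gr_{G,u}$. For $Y\subset X$, let $\tilde Y$ be its preimage in $G_\K$.
The morphism
\[\tilde X\to Z,\qquad g\mapsto\Ad_g^{-1}u\]
is $G_\calO$-equivariant, and
\begin{equation}\label{pseudo}
\tilde X\times_Z\tilde X=J_\K\times\tilde X.
\end{equation}
It is surjective on $\C$-points because $H^1(\K,J)=0$. It is formally smooth
because the orbit map of $u$ is smooth over $\K$. However, it need not have local
sections, since a $J$-torsor over $R((t))$ need not be trivial locally on
$\spec R$ (cf.\ \cite{BC}). The next three lemmas make up for this.

We call $Y\subset X$ \emph{admissible} if it is a $Q$-stable projective closed
subscheme. Such subschemes exhaust $X$, and $\tilde Y$ is then affine.
\end{s}

\begin{lem}\label{cover}
If $Y$ is admissible, then $\tilde Y$ is a $Q$-torsor over a scheme $B_Y$ that is
finite and finitely presented over $Z$. The map $B_Y\to Z$ induces isomorphisms
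on residue fields, and it is surjective for large $Y$.
\end{lem}

\begin{proof}
Let $y\in Z(\C)$. The orbit map of $y$ is smooth over $\K$, so near $y$ it has a
section given by $t$-adically convergent power series. Hence there is an $N$ such
that, for every $R$, each point of $Z(R)$ congruent to $y$ modulo $t^N$ is
conjugate to $y$ under $G(R[[t]])$. So the orbit $G_\calO y$ is the preimage in
$Z$ of an orbit in $\fg_N$. It is therefore a finitely presented, locally closed
subscheme. By quasi-compactness, $Z$ has a minimal nonempty closed invariant
subset, and this must be an orbit. After conjugating $u$, we may assume that
$u\in Z(\C)$ and that $G_\calO u$ is closed.

Put $Q_0=J_\K\cap G_\calO$. It is an affine group scheme over $\C$, hence
reduced, hence contained in $Q$. The map
$g\mapsto(\Ad_g^{-1}u,g^{-1}G_\calO)$ makes $\tilde X$ a $Q_0$-torsor over
\[B^0=\{(x,hG_\calO)\in Z\times\Gr_G\mid\Ad_h^{-1}x\in G_\calO u\}.\]
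Over each Schubert variety, $B^0$ is closed and finitely presented in the product
with $Z$. Its fiber over $u$ is $J_\K/Q_0$. So the affine group $Q/Q_0$ is
projective, and therefore finite. By (\ref{pseudo}), all fibers of $B^0\to Z$ are
then zero dimensional.

By descent, $Q_0\backslash\tilde Y$ is a closed subscheme of $B^0$ that is proper
and finitely presented over $Z$. It is thus finite over $Z$. Its quotient by the
free action of $Q/Q_0$ is $B_Y$.

A geometric fiber of $B_Y\to Z$ is a finite subset of a principal homogeneous
space under $\Pi$. The Galois group acts on this space by translations. Since
$\Pi$ is torsion free, it acts trivially. This proves the claim on residue
fields.

By \cite{KL} \S3, $X(\C)=J(\K)Y(\C)$ for large $Y$. The image of $B_Y$ is then
closed and contains $Z(\C)$, so it is all of $Z$.
\end{proof}

\begin{lem}\label{flat}
Let $\F$ be a finitely presented $\C[Z]$-module and $Y$ be admissible. Then there
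is an admissible $Y'\supset Y$ such that the map
\[\Tor_1^{\C[Z]}(\F,\C[B_{Y'}])\to\Tor_1^{\C[Z]}(\F,\C[B_Y])\]
is zero.
\end{lem}

\begin{proof}
Choose an \'etale cover $\spec R\to B_Y$ that lifts to a point
$g\in\tilde Y(R)$. Write $R=A/I$, where $A$ is a polynomial ring over $\C[Z]$ in
finitely many variables and $I$ is finitely generated.

The Artin-Rees lemma holds for $I$ and a finite presentation of $\F\otimes A$.
Indeed, it can be checked after adjoining the coordinates of $\A$. By Lemma
\ref{Newton}, the data then come from a noetherian ring by flat base change. So
$\Tor_1(\F,A/I^m)\to\Tor_1(\F,R)$ is zero for some $m$.

By formal smoothness, $g$ lifts to a $Z$-morphism $\spec A/I^m\to\tilde X$. It
lands in some $\tilde Y'$, so $\C[B_{Y'}]\to R$ factors through $A/I^m$. The
lemma follows, since $R$ is faithfully flat over $\C[B_Y]$.
\end{proof}

\begin{s}\label{tame}
From now on we fix an admissible $Y$ that contains a $\Pi$-translate of every
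irreducible component of $X_{red}$. Put $B=B_Y$, so that $f:B\to Z$ is
surjective. For large $n$, the finitely presented morphism
$B\times\A\to Z\times\A=Z^+$ is the base change of a finite $G_n$-equivariant
morphism $f:B_n\to Z_n$. This morphism also induces isomorphisms on residue
fields.

A \emph{tame sheaf} on $Z$ consists of a $G_\calO$-equivariant sheaf $\F$ on $Z$,
a $G_n$-equivariant coherent sheaf $\F_n$ on $Z_n$, and an equivariant
isomorphism between their pullbacks to $Z^+$. The ring $\C[Z^+]$ is a polynomial
ring over both $\C[Z]$ and $\C[Z_n]$. So $\F$ is finitely presented, and tame
sheaves form an abelian category. Tame sheaves on $B$ are defined in the same
way.
\end{s}

\begin{lem}\label{devissage}
Suppose that a class of tame sheaves on $Z$ contains $f_*\calG$ for every tame
$\calG$ on $B$, and contains the third term of a short exact sequence whenever it
contains the other two. Then it contains all tame sheaves.
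\end{lem}

\begin{proof}
Minimal primes commute with adjoining variables, and $G_\calO$ is connected. So
the minimal primes over a tame ideal are tame. We use induction on the dimension
of the support of $\F_n$. After filtering $\F$, we may assume that it is killed
by a tame prime $\mathfrak p$ whose zero set in $Z_n$ has at most this dimension.
Choose a prime $\mathfrak p'$ of $\C[B]$ lying over $\mathfrak p$. It is minimal
over $\mathfrak p\C[B]$, hence tame, and it has the same residue field. So the
kernel and cokernel of
$\F\to\F\otimes_{\C[Z]}\C[B]/\mathfrak p'$ have supports of smaller dimension.
\end{proof}

\section{Proof of Theorems \ref{BW} and \ref{commutant}}\label{main proof}

\subsection{Descent}

\begin{s}
Let $\F$ be tame and $Y'$ be admissible. The pullback of $\F$ to $\tilde Y'$
descends to a coherent sheaf $\F_{Y'}$ on $Y'$. Put
\[H_i(\F)=\varinjlim_{Y'}H^i(Y',\F_{Y'}\otimes\calL^k)^*.\]
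This is a $\hat J$-module, since $J_\K$ acts on $\tilde X$ over $Z$. In
particular, $H_0(\C[Z])=V_u$.

By Lemma \ref{flat}, the functor $\F\mapsto\{\F_{Y'}\}$ is exact up to inverse
systems whose transition maps are eventually zero. Hence a short exact sequence
of tame sheaves gives a long exact sequence of the modules $H_i$.

The action of $G_\calO$ on $V$ extends to $\hat G_\K$. So the bundle
$G_\K\times^{G_\calO}V$ is equivariantly isomorphic to $V\otimes\calL^k$.
Pullback to $\tilde Y'$ therefore gives maps
\[H^i(G_\calO,V\otimes\F)\to V\otimes H^i(Y',\F_{Y'}\otimes\calL^k).\]
The resulting compatible families are $J_\K$-invariant, so we obtain maps
\[\epsilon^i:H^i(G_\calO,V\otimes\F)\to\Hom_{\hat J}(H_i(\F),V),\]
which commute with connecting homomorphisms.
\end{s}

\begin{prop}\label{descent}
For every tame $\F$, the maps $\epsilon^i$ are isomorphisms, and the modules
$H_i(\F)$ have finite rank.
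\end{prop}

\begin{proof}
The functor $\Hom_{\hat J}(-,V)$ is exact by Lemma \ref{Heis}. By Lemma
\ref{devissage} and the five lemma, we may assume that $\F=f_*\calG$. Let
$\calG_Y$ be the $Q$-equivariant coherent sheaf on $Y$ that has the same pullback
to $\tilde Y$ as $\calG$. By (\ref{pseudo}),
\begin{equation}\label{base change}
\tilde X\times_ZB=J_\K\times^Q\tilde Y=J^-\times\Pi\times\tilde Y.
\end{equation}
As $f$ is affine, it follows that
\begin{equation}\label{induced}
H_i(f_*\calG)=\ind H^i(Y,\calG_Y\otimes\calL^k)^*.
\end{equation}
This has finite rank, and the target of $\epsilon^i$ is
$(V\otimes H^i(Y,\calG_Y\otimes\calL^k))^Q$.

On the other hand, $[B/G_\calO]=[Q\backslash Y]$ as stacks. So there is a
spectral sequence
\[H^j(Q,V\otimes H^i(Y,\calG_Y\otimes\calL^k))\Rightarrow
H^{i+j}(G_\calO,V\otimes\calG),\]
whose edge map is $\epsilon^i$. Its terms with $j>0$ vanish by Lemma
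\ref{Heis}(2).
\end{proof}

\subsection{Vertex operators}
Let $\kappa:V_u\to V$ be the dual of restriction. A linear map $V_u\to V$ is the
same as a section of $V\otimes\calL^k$ on $X$. We view such a section as a
$V$-valued function of the lifts $\hat g\in\hat G_\K$ of points $g\in\tilde X$.
In these terms,
\[\kappa:\hat g\mapsto\hat gv_0,\qquad
\epsilon^0(\phi):\hat g\mapsto\hat g\,\phi(\Ad_g^{-1}u)\quad(\phi\in\W).\]

\begin{prop}\label{extension}
For $\phi\in\W$, the field $\phi(u;z)$ commutes with $\hat J$. Moreover,
$\phi_m(u)\circ\kappa=0$ for $m<0$, and $\phi_0(u)\circ\kappa=\epsilon^0(\phi)$.
\end{prop}

\begin{proof}
The definitions in \ref{def W} make sense over any $\C$-algebra $R$. For
$g\in G_\K(R)$, put $g_z=g(z+t)\in G_\calO(R((z)))$. We claim that
\[\hat g\,\Y(v,z)\,\hat g^{-1}=\Y(g_zv,z)\qquad(v\in V).\]
The commutator formula of the vertex algebra $V$ (see \cite{FB}) reads
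$[\xi,\Y(v,z)]=\Y(\xi_zv,z)$ for $\xi\in\fg(\K)$. If $\xi$ lies in a root space
over $\K$, it acts locally nilpotently, and we can exponentiate. The root
subgroups generate $G(\K)$, so the claim holds for $\C$-points. It then holds for
all $R$, because the ind-scheme $G_\K$ is reduced \cite{LS}.

Since $\phi$ is equivariant, the claim gives
\begin{equation}\label{covariance}
\hat g\,\phi(x;z)\,\hat g^{-1}=\phi(\Ad_gx;z)
\qquad(x\in\fg_\K(R)).
\end{equation}
Taking $g\in J_\K$ proves the first statement. Now let $g\in\tilde X(R)$ and
$y=\Ad_g^{-1}u\in\fg(R[[t]])$. Then
\[\phi(u;z)\,\hat gv_0=\hat g\,\Y(\phi(y_z),z)v_0.\]
Here $\phi(y_z)\in V\otimes R[[z]]$ has constant term $\phi(y)$. By the vacuum
axiom, the right hand side is a power series with constant term $\hat g\phi(y)$.
\end{proof}

\begin{s}\emph{Proof of Theorem \ref{BW}.}
The center $C_G$ acts trivially on $\Gr_G$ and on $\calL$, so Lemma
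\ref{Heis}(3) applies to the subquotients of $H_i(\C[Z])$. Part (1) therefore
follows from Corollary \ref{Koszul} and Proposition \ref{descent}.

By the same two results, every $\hat J$-homomorphism $V_u\to V$ is
$\epsilon^0(\phi)$ for some $\phi\in\W$. By Proposition \ref{extension}, it
vanishes on $\ker\kappa$. Since $\ker\kappa$ is a direct summand of $V_u$, we get
$\Hom_{\hat J}(\ker\kappa,V)=0$. Hence $\ker\kappa=0$. The fibers
$\Gr_{G,t^nu}$ increase with $n$, and they eventually contain any given
projective subscheme of $\Gr_G$. This proves (2).

Let $g$ be as in (3), and suppose that $\epsilon^0(\phi)$ kills $\hat gv_0$. Then
$\phi$ vanishes at one regular point of $Z$, and so at all of them. As $Z$ is
integral, $\phi|_Z=0$. Thus the quotient of $V_u$ by the submodule generated by
$\hat gv_0$ has no nonzero map to $V$, and it is zero. \qed
\end{s}

\begin{s}\emph{Proof of Theorem \ref{commutant}.}
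The operators commute with $\hat J$ by Proposition \ref{extension}. The preceding
proof, applied to $t^nu$, shows that every $\hat J$-homomorphism $V_{t^nu}\to V$
is the restriction of some $\phi_0(t^nu)$. Write
$\phi((z+t)^nx)=\sum_iz^i\phi^i(x)$. This sum is finite, and $\phi^i\in\W$. Then
$\phi(t^nu;z)=\sum_iz^i\phi^i(u;z)$, which proves (1).

Let $V'$ be the right hand side of (2). It contains $V_u$ by Proposition
\ref{extension}. Let $\mathsf T$ be the translation operator of $V$. For
$\phi\in\W$ and $x\in\fg_\calO$, put
\[(\partial\phi)(x)=\phi_1(x)v_0=\mathsf T\phi(x)+d\phi_x(dx/dt).\]
Then $\partial\phi\in\W$ by (\ref{covariance}), and
$(\partial\phi)(u;z)=\partial_z\phi(u;z)$. So on $V'$, any finite linear
combination of the operators in (1) agrees with a single $\phi_0(u)$.

Suppose that $v\in V'\setminus V_u$. By semisimplicity and (1), there is a
$\phi\in\W$ such that $\phi_0(u)$ kills $V_u$ but not $v$. Then
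$\epsilon^0(\phi)=0$, so $\phi\in\fm_a\W$ by Proposition \ref{descent} and
Corollary \ref{Koszul}. For $c\in\fm_a$ and $\psi\in\W$, we have
$(c\psi)(u;z)=c(a_z)\psi(u;z)$ with $c(a_z)\in z\C[[z]]$. Hence $\phi_0(u)v=0$, a
contradiction. \qed
\end{s}

\begin{s}\emph{Proof of Corollary \ref{ADE}.}
Let $G$ be simply-laced and $k=1$. By \cite{FK} and \cite{Se},
$V^{T_\calO}=\C v_0$. So every $\phi\in\W$ maps $\ft_\calO$ into $\C v_0$. The
conjugates of $\ft_\calO$ are dense in $\fg_\calO$, so $\phi$ takes all its
values in $\C v_0$, and $\phi(u;z)$ is a scalar. By Theorem \ref{commutant}(1),
$V$ is irreducible under $\hat J$. Thus $V_u=V$, and Theorem \ref{rank} gives
$\vol(u)=d_J$. \qed
\end{s}

\section{The size of $V_u$}\label{size}
By Lemma \ref{devissage}, $[\C[Z]]=f_*\beta$ in the Grothendieck group of tame
sheaves, where $\beta$ is an integral combination of tame sheaves on $B$. Let
$\beta_Y$ and $\beta_n$ be the corresponding classes on $Y$ and $B_n$. They do
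not depend on $k$. We may assume that $u\in\fg(\calO)$.

\subsection{The rank}

\begin{s}
By Theorem \ref{BW}(1), (\ref{induced}) and Lemma \ref{Heis}(2),
\begin{equation}\label{Euler}
\rk V_u=\sum_i(-1)^i\dim H^i(Y,\beta_Y\otimes\calL^k).
\end{equation}
This is a polynomial in $k$. We will see that it is homogeneous because the
virtual tangent bundle of $[Z_n/G_n]$ is trivial.

The composite $\tilde Y\times\A\to B\times\A\to B_n$ induces a morphism
$Y\times\A\to[B_n/G_n]$. For large $m$ it factors through a morphism of finite
type
\[p:Y\times\A_m\to[B_n/G_n],\qquad\A_m=\A/t^m\A.\]
\end{s}

\begin{lem}\label{tangent}
The morphism $p$ is smooth and surjective. Its relative tangent bundle $T_p$ has
the same class in $K$-theory as a trivial bundle.
\end{lem}

\begin{proof}
The two maps in the composite are a $Q$-torsor and an affine bundle. They are
formally smooth and surjective, which gives the first statement.

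It is enough to compute $T_p$ on $Y\times0$. Let
$\fl=\{\sum b_i\nabla p_i(u)\mid b\in\A\}\subset\fj$, and consider the surjection
\[\psi:\fg(\K)\oplus\fj\to\fg(\K),\qquad\psi(\xi,\eta)=[u,\xi]+\eta.\]
The differential at $(g,0)$ of the map $(g,b)\mapsto\Ad_g^{-1}\theta_b(u)$ is
$\Ad_g^{-1}\psi$. Put $\fm_g=\Ad_g(t^n\fg(\calO))$. If $\psi(\xi,\eta)\in\fm_g$,
then $d\chi_u(\eta)\in t^n\fc(\calO)\subset S(a)\A$, and so $\eta\in\fl$. Hence
the relative tangent space of $\tilde X\times\A\to Z_n$ is $\psi^{-1}(\fm_g)$. By
(\ref{base change}), that of $\tilde Y\times\A\to B_n$ is its quotient by
$\fj_{<0}\oplus0$. Dividing by the kernels of $G_\calO\to G_n$ and $\A\to\A_m$,
we find
\[T_p=\psi^{-1}(\fm_g)/((\fj_{<0}\oplus\fm_g)\oplus t^m\fl).\]

Choose a lattice $\fm=t^{N}\fg(\calO)$ contained in $\fm_g$ over all of $Y$. We
may assume that $t^m\fl\subset\fm$. Put
$E=\psi^{-1}(\fm_g)/((\fj_{<0}\oplus\fm)\oplus t^m\fl)$. Then $E$ maps onto $T_p$
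with kernel the vector bundle $\fm_g/\fm$. It also maps onto $\fm_g/\fm$ by
$\psi$, with a kernel that does not depend on $g$. The lemma follows.
\end{proof}

\begin{s}
We use the equivariant Chow groups of \cite{EG}, with rational coefficients.
Smooth pullback and homotopy invariance give a map
$p^*:A^{G_n}_*(B_n)\to A_*(Y)$. If $\alpha$ is homogeneous and
$p^*\alpha\in A_j(Y)$, put
\[I(\alpha)=\frac1{j!}\int_Yc_1(\calL)^j\cap p^*\alpha,\]
with $I(\alpha)=0$ when $j<0$.
\end{s}

\begin{lem}\label{kernel}
If $f_*\alpha=0$ in $A^{G_n}_*(Z_n)$, then $I(\alpha)=0$.
\end{lem}

\begin{proof}
For a proper surjection $S'\to S$, the sequence
$A_*(S'\times_SS')\to A_*(S')\to A_*(S)\to0$ is exact (\cite{Ki}, Theorem 1.8).
Applying this to the Borel construction, we get
$\alpha=\pr_{1*}\gamma-\pr_{2*}\gamma$ for a class $\gamma$ on
$B_n\times_{Z_n}B_n$.

For $\pi\in\Pi$, put $Y_\pi=Y\cap\pi^{-1}Y$. By (\ref{pseudo}), $B\times_ZB$ is,
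up to nilpotents, the disjoint union of finitely many of the schemes $B_{Y_\pi}$.
On $B_{Y_\pi}$, the two projections are induced by the inclusion $Y_\pi\to Y$ and
by $\pi:Y_\pi\to Y$. We may assume that $n$ and $m$ were chosen so large that
this description holds at the finite level, compatibly with $p$. Then
$p^*\alpha$ is a sum of classes $\gamma_\pi-\pi_*\gamma_\pi$ with
$\gamma_\pi\in A_*(Y_\pi)$. Since $\pi^*\calL\cong\calL$, the lemma follows.
\end{proof}

\begin{s}\emph{Proof of Theorem \ref{rank}.}
The module $V_u$ has finite length by Proposition \ref{descent}. Let $\tau$ be
the equivariant Riemann-Roch map of \cite{EG} Theorem 3.1, normalized so that for
a free action it is the Riemann-Roch map of the quotient. It commutes with proper
pushforward. It commutes with smooth pullback up to the relative Todd class, so
$\tau(\beta_Y)=p^*\tau(\beta_n)$ by Lemma \ref{tangent}. Let $\tau_j$ be the
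component of $\tau(\beta_n)$ whose pullback lies in $A_j(Y)$. Then $\tau_\delta$
is the top component, and (\ref{Euler}) becomes
\[\rk V_u=\sum_{j=0}^\delta I(\tau_j)k^j.\]

The normal bundle of $Z_n$ in $\fg_n$ is equivariantly trivial, and $\fg_n$ is
the Lie algebra of $G_n$. So the virtual tangent bundle of $[Z_n/G_n]$ is
trivial, and
\[f_*\tau(\beta_n)=\tau(\C[Z_n])=[Z_n].\]
By Lemma \ref{kernel}, $I(\tau_j)=0$ for $j<\delta$.

Let $B'$ be an irreducible component of $B_n$ of top dimension. It maps
birationally onto $Z_n$, so $I(\tau_\delta)=I([B'])$ by Lemma \ref{kernel}. The
cycle $p^*[B']$ is the sum of a $Q$-orbit of $\delta$-dimensional components of
$X_{red}$. Since every such $B'$ dominates $Z_n$, the points $g$ with
$\Ad_g^{-1}u$ regular are dense in every $\delta$-dimensional component. These
points form one $J(\K)$-orbit. So $J(\K)$ permutes the $\delta$-dimensional
components transitively, with stabilizers contained in $Q$. A $Q$-orbit of them
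is therefore a set of representatives modulo $\Pi$, and $I([B'])=\vol(u)$. \qed
\end{s}

\subsection{The character}

\begin{s}
We prove Theorem \ref{character}, so now $u=t^n\rho$, with $n$ as in that
theorem. Then $J=T$, $\Pi=R_G$, and $\delta=n|\Phi|/2$ by \cite{KL}. The torus
$\mathbb T=T\times\G_m$ acts on $X$, where $\G_m$ rotates the loop. Rotation
combined with a dilation acts compatibly on $Z$. Choose $Y$ to be
$\mathbb T$-stable. The proof of Lemma \ref{devissage} is equivariant under the
connected group $\G_m$, so we may take $\beta_Y$ to be $\mathbb T$-equivariant.

We normalize characters so that $v_0$ has character $1$ and $e_\alpha t^{-j}$ has
character $q^je^\alpha$. For $\lambda\in R_G$, put
$\vartheta_\lambda=q^{k(\lambda,\lambda)/2}e^{k\iota\lambda}$, and let
$\sigma_\lambda$ be the substitution
$e^\nu\mapsto q^{\langle\nu,\lambda\rangle}e^\nu$. The translations act on
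characters of level $k$ by $h\mapsto\vartheta_\lambda\sigma_\lambda(h)$, and
$\vartheta_\lambda\sigma_\lambda(\vartheta_\nu)=\vartheta_{\lambda+\nu}$. Index
the $\mathbb T$-fixed points $x_\lambda$ of $\Gr_G$ so that $\calL^{-k}$ has
character $\vartheta_\lambda$ at $x_\lambda$.
\end{s}

\begin{s}
For an equivariant coherent sheaf $\calG$ on $Y$, the continuous dual of its
completed stalk at $x_\nu$ has a character $\mu_\nu(\calG)$, which is a rational
function. By the Lefschetz formula \cite{BFQ}, \cite{Th}, the dual of the Euler
characteristic of $\calG\otimes\calL^k$ is $\sum_\nu\vartheta_\nu\mu_\nu(\calG)$.
So Theorem \ref{BW}(1) and (\ref{induced}) give
\begin{equation}\label{sum}
(q)_\infty^r\ch V_u
=\sum_{\lambda,\nu}\vartheta_{\lambda+\nu}\,\sigma_\lambda(\mu_\nu(\beta_Y))
=\sum_\lambda\vartheta_\lambda\sigma_\lambda(\mu),
\end{equation}
where $\mu=\sum_\nu\sigma_{-\nu}(\mu_\nu(\beta_Y))$. The sum over $\nu$ is
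finite. The sum over $\lambda$ converges absolutely for $0<|q|<1$, provided no
$e^\alpha$ lies in $q^\Z$.

It remains to compute $\mu$. For a tame sheaf $\F$, take the direct limit over
$Y'$ of the duals of the completed stalks of $\F_{Y'}$ at $x_0$. By Lemma
\ref{flat}, this functor is exact. By (\ref{base change}), its value on
$f_*\calG$ has character $(q)_\infty^{-r}\sum_\nu\sigma_{-\nu}(\mu_\nu(\calG_Y))$.
Hence $(q)_\infty^{-r}\mu$ is the character of the distributions on the formal
neighborhood $X_0$ of $x_0$ in $X$.
\end{s}

\begin{s}
A point of $X_0$ over a local Artin ring $R$ is an element $g\in G(R[t^{-1}])$,
congruent to $1$ modulo $t^{-1}\fm_R$, such that $\Ad_g^{-1}\rho$ has degree at
most $n$ in $t^{-1}$. Consider the affine scheme
\[P=\{y=\rho+y_1t^{-1}+\cdots+y_nt^{-n}\mid\chi(y)=\chi(\rho)\}.\]
The formal neighborhood of $1$ in $G$ is $T$-equivariantly the product of those
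of $1$ in $T$ and of $\rho$ in its orbit. So $X_0$ is the product of $J^-$ and
the completion of $P$ at $\rho$. Therefore $\mu$ is the character of the graded
dual of $\C[P]$.

When all $e^\alpha$ are set to $1$, the definition of $\mu$ expresses it through
Hilbert series of graded modules of dimension at most $\delta$. Hence
\[\dim P\leq\delta=n\dim\fg-n\sum_id_i.\]
Now $P$ is defined in $\fg^n$ by the vanishing of the coefficients of $t^{-j}$ in
$p_i(y)$, for $1\leq j\leq nd_i$. So it is a complete intersection, and
\[\mu=\frac{\prod_i(q)_{nd_i}}
{(q)_n^r\prod_{\alpha\in\Phi}\prod_{j=1}^n(1-q^je^\alpha)}.\]
Substituting this in (\ref{sum}) proves Theorem \ref{character}. \qed
\end{s}

\end{document}
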